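# Polynomial Bézout bounds for Noetherian functions and the sharp o-minimality of period maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bézout theorem for solutions of arbitrary polynomial systems of differential equations on a bounded domain. The bound is polynomial in the degree, with the optimal exponent. We extend it to systems with logarithmic singularities, and we show that polynomial Bézout bounds imply sharp o-minimality. This proves the conjectures of Binyamini and Novikov that restricted Noetherian functions and Q-functions generate sharply o-minimal structures, and Binyamini's stronger conjecture for $\mathbb R_{\mathrm{LN,PF}}$. Wilkie's polylogarithmic bound on algebraic points follows for sets defined by period maps.

## 1. Introduction

### The problem

A *Noetherian chain* is a tuple $f=(f_1,\dots,f_k)$ of functions of $x=(x_1,\dots,x_n)$ such that

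$$\partial f/\partial x_j=G_j(x,f),\qquad j=1,\dots,n, \tag{1}$$

for polynomial maps $G_j$. If the system is triangular, the chain is *Pfaffian*. In that case Khovanskii [Kh] bounded the number of nondegenerate real solutions of

$$P_1(x,f(x))=\dots=P_n(x,f(x))=0 \tag{2}$$

by a polynomial in the degrees. Periods of algebraic families satisfy systems like (1), but these have singularities and are in general not triangular.

Binyamini and Novikov introduced *sharp o-minimality*, which asks for such polynomial bounds for all first-order definable sets. The following structures were conjectured to be sharply o-minimal:

1. the structure generated by restricted Noetherian functions [BN23, Conjecture 29];
2. the structure generated by Q-functions, that is, horizontal sections of regular flat connections over $\overline{\mathbb Q}$ with quasiunipotent monodromy [BN23, Conjecture 33];
3. the Pfaffian extension $\mathbb R_{\mathrm{LN,PF}}$ of the log-Noetherian structure $\mathbb R_{\mathrm{LN}}$ [B24, §1].

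### Previous results

* Polynomial bounds were known for the multiplicity of an isolated solution of (2) [GK], and for certain local deformations [BN15].
* For $n=1$, Novikov and Yakovenko [NY] gave an iterated exponential bound. Polynomial bounds for $n=1$ are due to Binyamini [B15] and Binyamini–Salant [BS]. They require algebraic coefficients in (1) and hypotheses on its invariant varieties.
* For general $n$, the polynomial bounds of [B22] depend on heights and blow up near improper intersections.
* The only uniform bound for general $n$ was Binyamini's [B24]. It is primitive recursive, and it makes $\mathbb R_{\mathrm{LN,PF}}$ effectively o-minimal.
* Sharp o-minimality was known for restricted Pfaffian functions [BV, BNZ22]. Binyamini, Carmon and Novikov [BCN] showed that $\exp$ can be adjoined to an analytically generated sharp structure containing the restricted exponential, such as $\mathbb R^{\mathrm{RE}}$.

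### New results

A solution of a square system is *nondegenerate* if the Jacobian is invertible there. We write $O_F(1)$ for a constant, and $\operatorname{poly}_F$ for a polynomial, depending only on $F$. Degree bounds are always at least 1.

**Theorem A.** *Let $f:(-1,1)^n\to(-1,1)^k$ satisfy (1), and put $m=n+k$. Suppose that all $G_j$ and $P_i$ have degree at most $D$, and that $|G_j(x,y)-G_j(x,y')|\le K|y-y'|$ on $(-1,1)^m$. Then (2) has at most*

$$2^{O(m^3)}(1+K)^n\,D^{m}$$

*nondegenerate solutions in $(-1,1)^n$. The implied constant is absolute.*

The exponent $m$ is optimal. Take $f_i=e^{\lambda_ix_1}/3$ with $\mathbb Q$-independent $\lambda_i\in(0,1)$. The monomials of degree at most $D$ in $x_1,f$ form an extended Chebyshev system, so some $P_1$ has $\binom{D+k+1}{k+1}-1$ simple zeros. For $i>1$ take $P_i(x_i)$ with $D$ simple zeros.

**Theorem B** (§3) gives a polynomial bound for log-Noetherian functions. **Theorem C** (§4) shows that, for smooth functions in an o-minimal structure, polynomial Bézout bounds imply sharp o-minimality. Together they give the main result.

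**Theorem D.**

1. *$\mathbb R_{\mathrm{LN,PF}}$ is sharply o-minimal, with sharp cell decomposition.*
2. *$\mathbb R_{\mathrm{LN},\exp}$ has a sharp filtration with sharp cell decomposition and sharp derivatives. For every set $X$ of format $F$ and degree $D$ in this filtration,*
$$\#X^{\mathrm{trans}}(g,H)\le\operatorname{poly}_F(D,g,\log H). \tag{3}$$

Here $X^{\mathrm{trans}}(g,H)$ is the set of points of $X$ of degree at most $g$ and height at most $H$ that lie on no connected positive-dimensional semialgebraic subset of $X$.

By [B24], $\mathbb R_{\mathrm{LN},\exp}$ contains the first two structures in the list above. It also contains period maps of polarized $\mathbb Z$-variations of Hodge structure and the uniformizations of Shimura varieties on fundamental domains. Sharp o-minimality passes to reducts, so all three conjectures follow.

In Theorems B and D the differential equations are part of the format. We do not claim polynomial dependence on them.

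### The method

Our approach has parallels with the zero-counting method of Binyamini, Novikov and Yakovenko [BNY]. They bound a variation of argument by a scale-invariant semialgebraic quantity derived from the differential equation. Following Grigoriev, they pass to a Grassmannian, where degenerations of the derived equation turn out to be only apparent. They then apply the argument principle on contours of bounded normalized length.

In §2 we work in several variables. We bound a solid angle, an analogue of the variation of argument, using a semialgebraic Gauss map into a Grassmannian. In §3 we apply the argument principle on analytic curves.

Nondegenerate solutions persist under small perturbations. So, when bounding their number, we may fix finitely many of them and then perturb the constant terms of the equations generically.

## 2. Proof of Theorem A

Cover $(-1,1)^n$ by $2^{O(n)}(1+K)^n$ open subcubes of half-side $1/(1+K)$ and rescale. This reduces the theorem to the case $K\le1$.

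On $B=(-1,1)^m$, with coordinates $z=(x,y)$, put

$$u=y-f(x),\qquad \omega=dy-\sum_jG_j(x,y)\,dx_j,\qquad L=\{u=0\}.$$

The $\mathbb R^k$-valued form $\omega$ is polynomial, and

$$du=\omega+|u|\sum_j b_j\,dx_j,\qquad |b_j|\le1. \tag{4}$$

No integrability of $\omega$ is assumed. Off $L$, let $\theta=u/|u|$. The *solid angle* of an $a$-dimensional submanifold $V\subset B$ is

$$\Theta(V)=\sum_{|J|=a}\int_{V\setminus L}|d\theta_J|,\qquad d\theta_J=d\theta_{j_1}\wedge\dots\wedge d\theta_{j_a}.$$

For $a=0$ this means $\#(V\setminus L)$. In this section $C$ denotes constants of size $2^{O(m^2)}$.

### A Rolle inequality for solid angles

For $a=1$ the next lemma is a variant of the Rolle theorem of Khovanskii and Yakovenko [KY]. Its proof is modelled on the monotonicity formula for minimal surfaces.

**Lemma 1.** *Let $1\le a\le k$. Let $W\subset B$ be a compact oriented $a$-manifold whose boundary misses $L$, and suppose that $\omega$ is injective on every $T_zW$. Let $\Xi(z)\in\Lambda^a\mathbb R^k$ be the unit $a$-vector of the oriented plane $\omega(T_zW)$. Let $(g_l)$ list $x_1,\dots,x_n$ and the coordinates of $\Xi$. Then*

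$$\#(W\cap L)+\Theta(W)\le C\Big(\Theta(\partial W)+\sum_{1\le|I|\le a}\int_{[-1,1]^{I}}\Theta\big(W\cap\{g_I=c\}\big)\,dc\Big). \tag{5}$$

*Proof.* On $W\setminus L$ consider the density

$$\mathcal E=\sum_{|I|\ge1,\ |I|+|J|=a}|dg_I\wedge d\theta_J|.$$

By the coarea formula, $\int\mathcal E$ is the sum on the right of (5).

Call a 1-form *tame* if it is a combination of the $d\theta_i$ and $dg_l$ with coefficients of size $2^{O(m)}$. Call it *negligible* if only the $dg_l$ occur. A wedge of $a$ tame forms, at least one of them negligible, is bounded by $C\mathcal E$. We write $\equiv$ for equality of $a$-forms up to an error bounded by $C\mathcal E$.

For an $\mathbb R^k$-valued 1-form $\eta$, let $\eta^r$ be the $\Lambda^r\mathbb R^k$-valued form $(v_1,\dots,v_r)\mapsto\eta v_1\wedge\dots\wedge\eta v_r$. Put

$$\nu=\omega/|u|,\qquad \psi=\nu-\theta\langle\theta,\nu\rangle.$$

By (4), the components of $d\theta-\psi$ are negligible. Define

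$$s=|\Xi\wedge\theta|,\qquad \alpha=\langle\Xi,\theta\wedge(d\theta)^{a-1}\rangle,\qquad \beta=(2-s)\alpha.$$

Then $s\in[0,1]$ is the distance from $\theta$ to $\omega(T_zW)$, and $\beta$ is a locally Lipschitz $(a-1)$-form.

*Computation of $d\beta$.* At a given point, choose a positive orthonormal basis $e_1,\dots,e_a$ of $\omega(T_zW)$ with

$$\theta=\kappa e_1+s\mathbf n,\qquad \kappa^2+s^2=1.$$

Here $\mathbf n$ is a unit normal to that plane, or $0$ if $s=0$. Write $\nu=\sum\nu_ie_i$. The form $\sigma=\nu_1\wedge\dots\wedge\nu_a$ is positive, and

$$\psi=s\nu_1\,(se_1-\kappa\mathbf n)+\sum_{i>1}\nu_ie_i .$$

It follows that

$$|\psi^a|=s\sigma,\quad \langle\Xi,\psi^a\rangle=s^2\sigma,\quad \langle\Xi,\theta\wedge\psi^{a-1}\rangle=\kappa\,\nu_2\wedge\dots\wedge\nu_a,\quad \langle\mathbf n,\psi\rangle=-\kappa s\,\nu_1 .$$

The components of $d\Xi$ are negligible, so

$$d\alpha\equiv a\langle\Xi,(d\theta)^a\rangle\equiv as^2\sigma.$$

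Where $s>0$, the form $ds$ differs from $\langle\mathbf n,d\theta\rangle$, and hence from the tame form $\langle\mathbf n,\psi\rangle$, by a negligible form. Therefore $ds\wedge\alpha\equiv-\kappa^2s\sigma$. This also holds almost everywhere on $\{s=0\}$, since $ds=0$ almost everywhere on that set. Thus

$$d\beta\equiv\big[1-s^2+as(2-s)\big]\,s\sigma .$$

The bracket is at least $1+2s(1-s)\ge1$. Since $s\sigma=|\psi^a|$ and $\psi^a\equiv(d\theta)^a$, we get

$$|(d\theta)^a|\le d\beta+C\mathcal E\qquad\text{almost everywhere.} \tag{6}$$

*The zeros of $u$.* At $z_0\in W\cap L$ the map $du=\omega$ is injective on $T_{z_0}W$, so there are finitely many such points. The orthogonal projection $v$ of $u$ to $\omega(T_{z_0}W)$ is an oriented chart of $W$ near $z_0$, and $u=v+O(|v|^2)$.

Rescale the sphere $|v|=\varepsilon$ to unit size and let $\varepsilon\to0$. Then $\theta$ tends to the identity in $C^1$, while $\Xi\to\Xi(z_0)$ and $s\to0$. Hence

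$$\int_{|v|=\varepsilon}\beta\longrightarrow2\operatorname{vol}(S^{a-1}).$$

Apply Stokes' theorem to $W$ with the balls $|v|<\varepsilon$ removed. Use (6) and $|\beta|\le2|(d\theta)^{a-1}|$, and let $\varepsilon\to0$. This gives

$$2\operatorname{vol}(S^{a-1})\,\#(W\cap L)+\int_{W\setminus L}|(d\theta)^a|\le2\,\Theta(\partial W)+C\int\mathcal E .$$

Since $\sum_J|d\theta_J|\le2^k|(d\theta)^a|$, this proves (5). ∎

### Induction on dimension

For $D'\ge D$, an *$(a,D')$-variety* is a set

$$V=\{z\in B:\ p_1=\dots=p_{m-a}=0,\ dp_1\wedge\dots\wedge dp_{m-a}\ne0\},\qquad\deg p_i\le D'.$$

Let $M_a(D')$ be the supremum, over these varieties, of

$$\#\{z\in V\cap L:\ \omega\text{ is injective on }T_zV\}+\Theta(V).$$

Bézout's theorem gives $M_0(D')\le (D')^m$. We claim that for $1\le a\le k$,

$$M_a(D')\le C\max_{b<a}M_b(4mD'). \tag{7}$$

Orient $V$ by the polynomial tangent $a$-vector $T$ that is Hodge dual to $dp_1\wedge\dots\wedge dp_{m-a}$. Then $E=\omega^a(T)$ is a polynomial map to $\Lambda^a\mathbb R^k$ of degree at most $mD'$. On $V$ it vanishes exactly where $\omega$ fails to be injective on $TV$.

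On $V\cap\{E=0\}$ we have $\psi^a=0$. So (4) gives, on this set,

$$\sum_{|J|=a}|d\theta_J|\le C\sum_{|I|\ge1,\ |I|+|J|=a}|dx_I\wedge d\theta_J|.$$

Almost every slice $V\cap\{x_I=c\}$ is an $(a-|I|,D')$-variety. By the coarea formula, this part of $V$ contributes at most the right side of (7).

For the rest of $V$, put $\chi=|E|^2\prod_i(1-z_i^2)$, a polynomial of degree at most $4mD'$. The sets $W_\eta=V\cap\{\chi\ge\eta\}$, $\eta>0$, exhaust $V\cap\{E\ne0\}$. They are compact, because $E\neq0$ forces $T\ne0$.

For almost every $\eta$, Lemma 1 applies to $W_\eta$, with $\Xi=E/|E|$. The boundary of $W_\eta$ lies in the $(a-1,4mD')$-variety obtained by adding the equation $\chi=\eta$.

If $c\ne0$, then near a point where $\Xi_l=c$ the function $\Xi_l-c$ is a nonvanishing multiple of $E_l^2-c^2|E|^2$. So almost every slice in (5) lies in an $(a-|I|,4mD')$-variety. There are $2^{O(m^2)}$ index sets $I$. Letting $\eta\to0$ proves (7).

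Iterating (7) gives

$$M_k(D)\le C^k\big((4m)^kD\big)^m=2^{O(m^3)}D^m.$$

Finally, $TL=\ker\omega$ along $L$. So each nondegenerate solution of (2) gives a point of $V\cap L$ at which $\omega$ is injective on $TV$, where $V$ is the $(k,D)$-variety defined by $P_1,\dots,P_n$. Theorem A follows. ∎

## 3. Logarithmic singularities

### Definitions and statement

We recall the definitions of [B24]. An *LN cell* $\mathcal C\subset\mathbb C^n$ is built one coordinate at a time. The coordinate $z_j$ ranges over one of the following:

* a disc $|z_j|<|r_j|$, with $r_j$ constant;
* a punctured disc $0<|z_j|<|r_j|$;
* an annulus $|r_j'|<|z_j|<|r_j|$.

We omit coordinates that vanish identically. The radii are nowhere vanishing LN functions of the previous coordinates.

The standard derivations are $r_j\partial_j$ for discs and $z_j\partial_j$ otherwise. An *LN chain* is a tuple $f$ of bounded holomorphic functions whose standard derivatives are polynomials in $f$. An *LN function* is a polynomial in such a chain. For $0<\delta<1$, the extension $\mathcal C^\delta$, when it exists, is obtained by replacing $r_j$ with $r_j/\delta$ and $r'_j$ with $\delta r'_j$.

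An *LN datum* is a triple $(\mathcal C,\delta,f)$, where $f$ is an LN chain on $\mathcal C^\delta$. We enlarge $f$ to contain the coordinates and the radii. The graphs of the restrictions $f|_{\mathcal C}$ generate $\mathbb R_{\mathrm{LN}}$.

We use two facts from [BN19] about a bounded holomorphic function on $\mathcal C^\delta$, restricted to $\mathcal C^{\delta'}$ with $\delta'>\delta$. First, the restriction is definable in $\mathbb R_{\mathrm{an}}$. Second, by the monomialization lemma, if the function vanishes nowhere then it is a Laurent monomial in $z$ times a function $U$ with $\log|U|$ bounded.

Call the functions $z_j$, $z_j/r_j$ and $r_j'/z_j$ *simple*, and put $\mathcal C'=\mathcal C^{\sqrt\delta}\cap(\mathbb C^*)^n$. Every datum has the following properties.

**(a)** There is $c_0>0$ such that $(z_je^{w_j})_j\in\mathcal C^\delta$ whenever $z\in\mathcal C'$ and all $|w_j|<c_0$.

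**(b)** The number of nondegenerate solutions in $\mathcal C'$ of $n$ equations "simple function $=$ constant" is bounded independently of the constants.

Property (b) follows from definability in $\mathbb R_{\mathrm{an}}$. Property (a) holds for any two strictly nested extensions, by induction on $n$. Indeed, by monomialization, $\log|r_n|$ and $\log|r_n'|$ are each the sum of a linear function of the $\log|z_j|$ and a bounded pluriharmonic function. Hence they are uniformly Lipschitz in $w$ on polydiscs of half the radius given by the induction hypothesis.

The *format* of a datum is an integer bounding all of the following: $n$, the length and supremum of $f$, the degrees and coefficients of its equations, $1/\delta$, $1/(1-\delta)$, the inverse disc radii, $1/c_0$, and the bound in (b).

**Theorem B.** *On a product of the cells of at most $F$ LN data of format at most $F$, a square system of polynomials of degree at most $D$ in the chains has at most $\operatorname{poly}_F(D)$ nondegenerate solutions.*

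### Choosing a contour

**Lemma 2.** *Let $Y$ be a Riemann surface, possibly disconnected. Let $h$ be a proper holomorphic map from $Y$ to the open ball of radius 4 in $\mathbb C^q$, nonconstant on each component. Measure lengths and areas through $h$. Let $p\ge1$. Suppose that $Y$ has area at most $p$, and that $g:Y\to\mathbb C^*$ is holomorphic and takes each regular value at most $p$ times.*

*Then for each $\varepsilon\in(0,1)$ there is a set $T\subset\mathbb R$, covered by $\operatorname{poly}(p/\varepsilon)$ unit intervals, with the following property. For all $\mu\in(1,2)$ outside a set of measure at most $\varepsilon$, we have $\log|g|\in T$ on $\{|h|=\mu\}$.*

*Proof.* Put $v=\log|g|$ and $\eta=\varepsilon/(308p^2)$. Let $\ell(\tau)$ be the length of $\{v=\tau\}$. On a regular level, $\int|d\arg g|\le2\pi p$. The Cauchy–Schwarz inequality therefore gives the length–area estimate

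$$\int\ell(\tau)^2\,d\tau\le2\pi p\cdot\operatorname{area}(Y)<7p^2.$$

So every interval of length $\Lambda=7p^2/\eta^2$ contains a regular value $\tau$ with $\ell(\tau)\le\eta$.

Remove finitely many points from $\mathbb R$, leaving at most $22p$ open intervals, each with preimage under $v$ of area at most $1/20$. Let $T$ be the closed $\Lambda$-neighbourhood of the removed points. Then $\{v\notin T\}$ is covered by at most $22p$ sets $S=\{a\le v\le b\}$ of area at most $1/20$. Each of $a,b$ is either infinite or a regular value with $\ell\le\eta$.

Fix such a set $S$, and let $A(r)$ be the area of $S\cap\{|h|\le r\}$. The area of a compact piece of $Y$ is at most the square of its boundary length. This follows from Stokes' theorem, using on each boundary loop the primitive $\frac i2\sum_j(h_j-h_j(y_0))\,d\bar h_j$, where $y_0$ lies on that loop. With the coarea inequality we get

$$\sqrt{A(r)}\le A'(r)+2\eta\qquad\text{for almost every }r<4.$$

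If $A(3)\ge16\eta^2$, then $(\sqrt A)'\ge1/4$ almost everywhere on $(3,4)$. Then $S$ would have area at least $1/16$, which is false. Hence $A(3)<16\eta^2$.

Let $y\in S$ with $|h(y)|<2$. If the ball of radius $3\eta$ about $h(y)$ missed $h(\partial S)$, Lelong's inequality would give $A(3)\ge9\pi\eta^2$. So $h(y)$ is within $3\eta$ of the image of some component of $\partial S$.

That component has length at most $\eta$, so by properness it is a closed loop. On it, $\arg g$ covers the circle. Thus $\partial S$ has at most $2p$ such loops, and each accounts for an interval of values $|h(y)|$ of length at most $7\eta$. The exceptional values of $\mu$ have total measure at most $22p\cdot2p\cdot7\eta=\varepsilon$. ∎

### Proof of Theorem B

Let $n$ be the dimension of the product, $f$ the combined chain, and $R>1$ the least of the numbers $\delta^{-1/2}$. Properties (a) and (b) pass to the product, with constants depending only on $F$. For (b), note that a nondegenerate system of simple equations splits into square systems on the factors.

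Fix finitely many nondegenerate solutions. After a perturbation, their coordinates are nonzero. For each disc or punctured disc, put $r_j'=\varepsilon_0r_j$, with $\varepsilon_0$ so small that $|r_j'|<|z_j|$ at these solutions. We also call these new functions $r'_j/z_j$ simple. This does not affect (b), since their level sets are those of $z_j/r_j$.

Let $h=(z_j/r_j,\ r_j'/z_j)_{j\le n}$. For $1\le\rho\le R$, let $X(\rho)$ be the set where all $|h_i|<\rho$. Induction on the coordinates shows that $h$ maps $X(\rho)$ properly to the polydisc of radius $\rho$. Our solutions lie in $X(1)$.

Choose equally spaced numbers $R=\rho_0>\dots>\rho_n=1$. Consider systems $Q_1=c_1,\dots,Q_n=c_n$ in which at least $n-s$ of the $Q_i$ are simple and the others are polynomials of degree at most $D$ in $f$. Let $N_s$ be the supremum of the number of their nondegenerate solutions in $X(\rho_s)$. By (b), $N_0=O_F(1)$. It suffices to prove

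$$N_s\le\operatorname{poly}_F(N_{s-1},D). \tag{8}$$

We may assume that $Q_n$ is a polynomial in $f$, and that at most $s-1$ of the other $Q_i$ are not simple. After a generic perturbation,

$$Y=\{z\in X(\rho_{s-1}):Q_i=c_i\text{ for }i<n\}$$

is a regular level set, and $Q_n-c_n$ has isolated zeros on it. On $Y$, every simple function takes each regular value at most $N_{s-1}$ times. In particular, the area of $Y$ measured through $h$ is at most $2n\pi R^2N_{s-1}$.

Cover the polydisc of radius $\rho_s$ by $O_F(1)$ balls of radius $1/O_F(1)$ whose fourfold dilates lie in the polydisc of radius $\rho_{s-1}$. Fix one ball. Translate and scale $h$ to a map $\tilde h$ for which this is the unit ball.

Apply Lemma 2 to $Y\cap\{|\tilde h|<4\}$ and each $g=z_j$, with $\varepsilon=1/(2n)$. We obtain a regular value $\mu\in(1,2)$ of $|\tilde h|$ such that, on the compact contour $\gamma=Y\cap\{|\tilde h|=\mu\}$:

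* $Q_n\ne c_n$;
* each $\log|z_j|$ lies in a union of $\operatorname{poly}_F(N_{s-1})$ unit intervals.

By the argument principle, the number of zeros of $Q_n-c_n$ inside $\gamma$ is at most the number of points of $\gamma$ where $\arg(Q_n-c_n)$ equals a given regular value $\vartheta$. These points are nondegenerate solutions of the real system

$$Q_i=c_i\ \ (i<n),\qquad|\tilde h|^2=\mu^2,\qquad\operatorname{Im}\big(e^{-i\vartheta}(Q_n-c_n)\big)=0 .$$

After we clear nonvanishing denominators, this system has degree $O_F(D)$ in $\operatorname{Re}f,\operatorname{Im}f$.

Use the coordinates $w_j=\log z_j$, with $0\le\operatorname{Im}w_j<2\pi$. The points in question are covered by $\operatorname{poly}_F(N_{s-1})$ open real cubes of half-side $c_0/2$, centred at some of these points. By (a), on each cube $(\operatorname{Re}f,\operatorname{Im}f)$ is a real Noetherian chain whose size, degrees and coefficients are $O_F(1)$.

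After rescaling, Theorem A bounds the number of points in each cube by $\operatorname{poly}_F(D)$. Summing over the cubes and the balls gives (8). ∎

## 4. Bézout bounds imply sharp o-minimality

### Definitions and statement

We follow [BNZ22]. An *FD-filtration* on an o-minimal expansion of the real field is an increasing, exhaustive family $\Omega_{F,D}$ of collections of definable sets. One calls $F$ the *format* and $D$ the *degree*. The filtration is *presharp* if:

* a subset of $\mathbb R$ in $\Omega_{F,D}$ has at most $\operatorname{poly}_F(D)$ components;
* the format bounds the ambient dimension, and $\{P=0\}\in\Omega_{n,\deg P}$ for polynomials in $n$ variables;
* complements, projections along the last coordinate and products with $\mathbb R$ raise the format by one and preserve the degree;
* binary unions and intersections raise the larger format by one and add the degrees.

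It is *sharp* if, moreover, complements and projections preserve the format, and arbitrary finite unions and intersections preserve the largest format and add the degrees.

Call an output *controlled* if its complexity is $(O_F(1),\operatorname{poly}_F(D))$ whenever the inputs have complexity $(F,D)$. Two filtrations are *equivalent* if each controls the other.

*Sharp cell decomposition* means that any $k$ sets in $\Omega_{F,D}$ admit a compatible decomposition into $\operatorname{poly}_F(D,k)$ controlled cells. *Sharp derivatives* means the following: if $\varphi:\mathbb R^e\to\mathbb R$ has graph in $\Omega_{F,D}$, then $\partial^\beta\varphi$, on the open set where $\varphi$ is $C^{|\beta|}$, has format $O_F(1)$ and degree $\operatorname{poly}_F(D,|\beta|)$.

We use two theorems of Binyamini, Novikov and Zak.

* [BNZ22] Let $\Omega$ be presharp. Let $\Omega^*_{F,D}$ consist of the finite unions of projections of sets $X_i^\circ$, where $X_i^\circ$ is a connected component of some $X_i\in\Omega_{F,D_i}$ and $\sum D_i\le D$. Then $\Omega^*$ is equivalent to a sharp filtration with sharp cell decomposition, in which the sets of $\Omega$ are controlled.
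* [BNZ24, Theorem 1] A sharp filtration with sharp cell decomposition and sharp derivatives satisfies (3).

A *generator* is a $C^\infty$ map $f:U\to\mathbb R^k$, with $U\subset\mathbb R^n$ open, whose graph is closed in $\mathbb R^{n+k}$. It comes with an integer format, at least $n+k$.

Given a set of generators, an *elementary function of complexity $(F,D)$* is a function on a product

$$Z=\mathbb R^{n_0}\times U_1\times\dots\times U_q$$

that is a polynomial of degree at most $D$ in the coordinates and in the partial derivatives of order at most $F$ of generators $f_i:U_i\to\mathbb R^{k_i}$. Here $n_0$, $q$ and the formats of the $f_i$ are at most $F$.

**Theorem C.** *Let $\mathcal G$ be a set of generators, all definable in one o-minimal expansion of the real field. Assume:*

**(B)** *every square system of elementary functions of complexity $(F,D)$ has at most $\operatorname{poly}_F(D)$ nondegenerate solutions.*

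*Then the structure generated by $\mathcal G$ has a sharp filtration with sharp cell decomposition. If each generator satisfies a system (1) of degree at most its format, this filtration also has sharp derivatives.*

The use of successively smaller parameters below comes from Wilkie [Wi]; see also [BeS]. We combine it with the classical elimination of quantifiers by test points.

### Multifunctions

Say that a property of $t=(t_1,\dots,t_r)$ holds *for small $t$* if it holds for all sufficiently small $t_1>0$, then all sufficiently small $t_2>0$ depending on $t_1$, and so on. By o-minimality, a definable property either holds for small $t$ or fails for small $t$. A definable function therefore has a corresponding limit $\lim_t$ in $[-\infty,\infty]$.

Let $p(x,t,z)$ and $\gamma(x,t,z)$ be elementary maps on $\mathbb R^e\times\mathbb R^r\times Z$, where $p$ has $\dim Z$ components. Fix $x$. For small $t$, the nondegenerate solutions of $p(x,t,\cdot)=0$ can be listed definably as $z^1(t),\dots,z^N(t)$. Put

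$$\Gamma(x)=\big\{\lim\nolimits_t\gamma(x,t,z^i(t)):\ 1\le i\le N,\ \text{the limit is finite}\big\}.$$

A *multifunction of complexity $(F,D)$* is a union of at most $F$ such maps $\Gamma$, with $p$ and $\gamma$ of complexity $(F,D)$. By (B),

$$\#\Gamma(x)\le\operatorname{poly}_F(D)\qquad\text{for every }x.$$

Unions and products of two multifunctions are controlled multifunctions. For products, use the same $t$ and disjoint unknowns. If $P$ is a polynomial map, then $x\mapsto\{P(x)\}$ and $x\mapsto\{(w,P(w)):w\in\Gamma(x)\}$ are controlled multifunctions, and $P(\Gamma(x))$ is contained in one.

Adding an unknown $z_0$ and the equation $z_0\det(\partial p/\partial z)=1$, we may assume that *all* solutions are nondegenerate. By Cramer's rule, the derivative of $\gamma$ along the solutions with respect to a parameter is then a controlled elementary map.

**Lemma 3.** *Let $\Gamma(x,s)\subset\mathbb R^n$ be a multifunction of $(x,s)\in\mathbb R^e\times\mathbb R$. There is a controlled multifunction $\Delta(x)\subset\mathbb R$ such that, for every $x$ and every open interval $I$ missing $\Delta(x)$:*

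1. *the graph of $\Gamma(x,\cdot)$ over $I$ is a finite disjoint union of graphs of continuous maps, called its branches;*
2. *each coordinate of each branch vanishes identically or nowhere.*

*Proof.* First consider one system $(p,\gamma)$ with all solutions nondegenerate. Let $\rho$ be the sum of the squares of the coordinates of $Z$ and of the components of its generators. The graphs are closed, so $\rho$ is proper on $Z$. Let $\lambda$ run over the functions $\gamma_i^2$ and $(d\gamma_i/ds)^2$, with derivatives taken along the solutions.

Define $\Delta$ with unknowns $(s,z)$, output $s$, and limit parameters $(\varepsilon,t,\eta)$, in that order. Take the union over the systems consisting of $p=0$ and one of

$$\eta\rho=1,\qquad\lambda=\varepsilon+\eta,\qquad(\varepsilon+\eta)\lambda=1. \tag{9}$$

Fix $x$ and a compact interval $I'\subset I$ of positive length. For small $(\varepsilon,t,\eta)$, none of these systems has a nondegenerate solution with $s\in I'$. Otherwise the limit of $s$ would lie in $I'\cap\Delta(x)$.

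For fixed $(\varepsilon,t)$, the functions $\rho$ and $\lambda$ have finitely many critical values on the curve $\{p=0\}$. So for small $\eta$ all solutions are nondegenerate. Hence, for small $(\varepsilon,t,\eta)$, there are no solutions over $I'$ at all.

Let $M_t$ be the part of $\{p=0\}$ over $I'$. For small $t$, the first equation in (9) shows that the definable set $\rho(M_t)$ is bounded. So $M_t$ is compact. Its projection to $I'$ is a local homeomorphism, so $M_t$ is a finite disjoint union of smooth graphs over $I'$. Number them lexicographically at the left endpoint.

Let $\varphi_t(s)$ be a coordinate of $\gamma$ along one of these graphs, and let $\varphi(s)=\lim_t\varphi_t(s)$. The other equations in (9) and the intermediate value theorem give:

$(*)$ For small $(\varepsilon,t)$, neither $\varphi_t^2$ nor $(\varphi_t')^2$ takes values on $I'$ strictly on both sides of $\varepsilon$, or strictly on both sides of $1/\varepsilon$.

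The same then holds for $\varphi^2$, for all small $\varepsilon$. So $\varphi$ vanishes identically or nowhere, and it is finite everywhere or nowhere.

Suppose $\varphi$ is finite. By the mean value theorem, $\min_{I'}|\varphi_t'|$ is bounded for small $t$. Fix a sufficiently small $\varepsilon$. Then $(*)$ gives $|\varphi_t'|\le\varepsilon^{-1/2}$ on $I'$ for small $t$. Hence $\varphi$ is Lipschitz.

Doing this for every system, we find that $\Gamma(x,\cdot)$ is a finite union of continuous graphs over $I'$ satisfying assertion 2. Enlarge $\Delta$ by applying the same construction to $\{(w,w',w-w'):w,w'\in\Gamma\}$. Then any two of these graphs coincide or are disjoint. Exhausting $I$ by compact intervals completes the proof. ∎

### Formulas

Consider first-order formulas whose atoms are polynomial equations and conditions $(\xi,\upsilon)\in\operatorname{graph}f$, with $f\in\mathcal G$. A formula has complexity $(F,D)$ if the polynomials have degree at most $D$, and the formats and the numbers of variables and logical symbols are at most $F$.

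**Proposition 4.** *Given a formula $\phi(w)$ and a multifunction $\Gamma(x,s)$, the controlled multifunction $\Delta$ of Lemma 3 can be chosen so that $\phi$ has constant truth value along each branch.*

*Proof.* We use induction on $\phi$, for all $\Gamma$ at once. We always include in $\Delta$ the multifunction that Lemma 3 gives for $\Gamma$. Then every continuous selection of $\Gamma(x,\cdot)$ over $I$ is a branch.

*Atoms.* For $P(w)=0$, put $\Gamma^+=\{(w,P(w)):w\in\Gamma\}$. For $(\xi,\upsilon)\in\operatorname{graph}f$, where $\xi,\upsilon$ are subtuples of $w$, put

$$\Gamma^+=\{(w,\upsilon-f(\xi)):w\in\Gamma,\ \xi\in U\}.$$

This is a controlled multifunction. To obtain it, add an unknown $\xi'\in U$, equate it to the $\xi$-part of $\gamma$, and append $\upsilon-f(\xi')$ to the output. No extra finite limits arise, because the graph of $f$ is closed.

In both cases, $\phi(w)$ holds for $w\in\Gamma$ exactly when $(w,0)\in\Gamma^+$. Apply Lemma 3 to $\Gamma^+$. A branch through $(w,0)$ has its last coordinates identically zero, and it projects to the branch of $\Gamma$ through $w$. So $\phi$ holds along that whole branch.

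*Boolean operations.* Take the union of the multifunctions $\Delta$.

*Quantifiers.* Let $\phi(w)=\exists y\,\phi_1(w,y)$. Apply the induction hypothesis to $\phi_1$ and the multifunction $((x,s),y)\mapsto\Gamma(x,s)\times\{y\}$, with $y$ as the distinguished variable. We get $\Delta_1(x,s)$ such that, for each $w\in\Gamma(x,s)$, the truth value of $\phi_1(w,\cdot)$ is constant on every interval missing $\Delta_1(x,s)$.

Choose a controlled multifunction $T(x,s)$ containing all numbers

$$(a+b)/2+c,\qquad a,b\in\Delta_1(x,s)\cup\{0\},\quad c\in\{-1,0,1\}.$$

It contains $\Delta_1(x,s)$ and meets every complementary interval. So, for $w\in\Gamma(x,s)$,

$$\phi(w)\iff\phi_1(w,y)\text{ for some }y\in T(x,s).$$

Now apply the induction hypothesis to $\phi_1$ and $\Gamma\times T$. If $\phi$ holds at a point $w$ of a branch of $\Gamma$, choose a witness $y\in T$. Then $\phi_1$ holds along the branch through $(w,y)$, so $\phi$ holds along the branch through $w$.

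The whole induction uses $O_F(1)$ controlled constructions. ∎

### Proof of Theorem C

Give the graph of each generator its format and degree 1. Let $\Omega$ be the smallest filtration containing these graphs and satisfying all the presharp axioms except the first. Every set in $\Omega_{F,D}$ is defined by a controlled formula.

For a subset of $\mathbb R$, apply Proposition 4 to $\Gamma(s)=\{s\}$. The boundary of the subset lies in a set $\Delta$ of size $\operatorname{poly}_F(D)$. So $\Omega$ is presharp, and [BNZ22] gives the first assertion.

Now assume that the generators satisfy (1). Let $\varphi:\mathbb R^e\to\mathbb R$ have graph $\bigcup_i\pi(X_i^\circ)\in\Omega^*_{F,D}$.

Proposition 4 also holds for the condition $w\in X_i^\circ$, since a branch contained in $X_i$ stays in one component. By the quantifier step, it holds for $\pi(X_i^\circ)$. Apply it to the multifunction $\{(x,s)\}$. The fibres of a graph contain no intervals, so $\varphi(x)$ lies in the union of at most $D$ controlled multifunctions of $x$.

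Consider each of their systems $(p,\gamma)$, with all solutions nondegenerate. By (1), we may write $p$ and $\gamma$ as polynomials in the coordinates and the generators alone. Differentiation in $x_j$ along the solutions is a derivation with polynomial coefficients of degree $\operatorname{poly}_F(D)$. So $\partial^\beta\gamma$ is a polynomial of degree $\operatorname{poly}_F(D,|\beta|)$ in the same variables.

Let $\Gamma^\beta$ be the union of the multifunctions with outputs $(\gamma,\partial^\beta\gamma)$, and put

$$R_\beta=\{(x,y):(\varphi(x),y)\in\Gamma^\beta(x)\}.$$

Each limit is expressed by a formula with $O_F(1)$ logical symbols. So $R_\beta$ has format $O_F(1)$ and degree $\operatorname{poly}_F(D,|\beta|)$ in the sharp filtration.

*Claim: outside a nowhere dense set of $x$, $R_\beta$ is the graph of $\partial^\beta\varphi$.*

List the solutions of each system lexicographically, and let $\gamma_t^i(x)$ be the resulting outputs. There is a definable family of nowhere dense sets $B_t$ with the following property. Off $B_t$, each $\gamma^i_t$ is locally undefined or smooth, and its derivatives of order at most $|\beta|+1$ have locally constant sign.

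Limits of definable families do not increase dimension [vdD]. So $\{x:\lim_t\operatorname{dist}(x,B_t)=0\}$ is nowhere dense. A generic $x$ therefore has a ball around it that misses $B_t$ for small $t$. We may also assume that on this ball each limit $\gamma^i=\lim_t\gamma_t^i$ is undefined, infinite or $C^{|\beta|}$.

If smooth convex or concave functions of one variable converge pointwise to a differentiable function, their derivatives converge too. Applying this repeatedly along coordinate lines gives $\partial^\beta\gamma_t^i\to\partial^\beta\gamma^i$ for the finite limits. Some $\gamma^i$ equals $\varphi$ at $x$. For generic $x$, every such $\gamma^i$ equals $\varphi$ near $x$. This proves the claim.

Define a partial function $\varphi_\beta$ by setting $\varphi_\beta(x)=y$ if, for every $\varepsilon>0$, the set

$$\{x':\exists y'\ \ (x',y')\in R_\beta,\ |y'-y|<\varepsilon\}$$

is dense near $x$. By the claim, $\varphi_\beta=\partial^\beta\varphi$ wherever $\varphi$ is $C^{|\beta|}$.

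The function $\varphi$ is $C^r$ near $x$ exactly when the following hold near $x$:

* $\varphi_0=\varphi$;
* $\varphi_\beta$ is defined and continuous for $|\beta|\le r$;
* $\partial_j\varphi_\beta=\varphi_{\beta+e_j}$ for $|\beta|<r$ and all $j$.

These are $\operatorname{poly}_F(r)$ conditions, each of format $O_F(1)$ and degree $\operatorname{poly}_F(D,r)$. In a sharp filtration their intersection obeys bounds of the same form. This proves sharp derivatives. ∎

## 5. Proof of Theorem D

### The structure $\mathbb R_{\mathrm{LN}}$

Given an LN datum, regard $\mathcal C$ as an open subset of $\mathbb R^{2n}$. Let $\Phi$ be the product of the following positive bounded functions:

* $|r_j|^2-|z_j|^2$, for all $j$;
* $|z_j|^2$, for punctured discs and annuli;
* $|z_j|^2-|r'_j|^2$, for annuli.

Take $(\operatorname{Re}f,\operatorname{Im}f,1/\Phi)$ as a generator. Its graph is closed, because $\Phi\to0$ at the boundary of $\mathcal C$. It is definable in $\mathbb R_{\mathrm{an}}$. It satisfies a system (1), because each $1/z_j$ that is needed is a polynomial in its components. Give it a format bounding that of the datum, the dimension of the ambient space of its graph, and the degree of this system.

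To check (B), fix finitely many nondegenerate solutions of an elementary system. Clear the powers of the functions $\Phi$. Rescale the free variables $x_0\in\mathbb R^{n_0}$ so that these solutions lie in the unit polydisc. The equations are now polynomials of degree $O_F(D)$ in $x_0$, $f(z)$ and $\overline{f(z)}$.

Let $x_0$ be complex, and replace $\overline{f(z)}$ by the conjugate chain in an independent variable on the conjugate cell. Each real nondegenerate solution gives a complex nondegenerate solution $(x_0,z,\bar z)$. So Theorem B gives (B), and Theorem C shows that $\mathbb R_{\mathrm{LN}}$ is sharply o-minimal. Fix the resulting filtration $\Omega$.

### Pfaffian extensions

The structure $\mathbb R_{\mathrm{LN,PF}}$ is obtained by adjoining the smooth solutions $\zeta:U\to\mathbb R^k$ of triangular systems

$$\partial_j\zeta_i=G_{ij}(x,\zeta_1,\dots,\zeta_i). \tag{10}$$

Here the open set $U$ and the smooth functions $G_{ij}$ on $U\times\mathbb R^i$ are definable in $\mathbb R_{\mathrm{LN}}$. The next lemma is Khovanskii's argument [Kh].

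**Lemma 5.** *Let $\zeta$ satisfy (10) on $U\subset\mathbb R^N$. Let $\rho:U\to[0,\infty)$ be smooth and proper, and let $P_1,\dots,P_N$ be smooth on $U\times\mathbb R^k$. If $\rho$, the $G_{ij}$ and the $P_l$ have graphs in $\Omega_{F,D}$, then $P(x,\zeta(x))=0$ has at most $\operatorname{poly}_F(D)$ nondegenerate solutions.*

*Proof.* We use induction on $k$, which is at most $F$. For $k=0$, the nondegenerate solutions form a controlled finite set, and sharp o-minimality applies.

For $k>0$, put $\zeta'=(\zeta_1,\dots,\zeta_{k-1})$ and fix finitely many nondegenerate solutions. After a generic perturbation,

$$Y=\{(x,y):P(x,\zeta'(x),y)=0\}$$

is a regular level curve, closed in $U\times\mathbb R$, on which $y-\zeta_k(x)$ has only simple zeros.

Let $J$ be the determinant of the differentials of the $P_l(x,\zeta'(x),y)$ and the form $dy-\sum_jG_{kj}(x,\zeta',y)\,dx_j$. It is a controlled smooth function of $(x,\zeta',y)$. At a zero of $y-\zeta_k$, it equals the derivative of $y-\zeta_k$ along a fixed nonvanishing tangent field of $Y$. So $J$ has opposite signs at consecutive zeros.

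Hence the number of chosen solutions is at most

$$\#(Y\cap\{J=\eta\})+\#(Y\cap\{\rho+y^2=R\}),$$

for a small regular value $\eta$ and a large regular value $R$. The second term accounts for the noncompact components. Both terms count nondegenerate solutions of controlled systems on $U\times\mathbb R$ that involve only $\zeta'$. The induction hypothesis applies, with the proper function $\rho+y^2$. ∎

By Tamm's theorem [Ta], the analytic locus of a globally subanalytic function is its $C^r$ locus for some $r$. So the reduct $\mathbb R_{\mathrm{LN}}$ of $\mathbb R_{\mathrm{an}}$ has analytic cell decomposition.

Decompose the domain $U$ in (10) into analytic cells. Each is definably and analytically diffeomorphic to some $\mathbb R^e$, and (10) pulls back to a system of the same form. Thus $\mathbb R_{\mathrm{LN,PF}}$ is generated by the LN generators and the solutions of (10) with $U=\mathbb R^e$.

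The latter have closed graphs. Give each a format bounding the formats and degrees of its $G_{ij}$. All these generators are definable in the Pfaffian closure of $\mathbb R_{\mathrm{an}}$, which is o-minimal [Sp].

By (10), every elementary function is a controlled $\mathbb R_{\mathrm{LN}}$-definable smooth function of the coordinates and the Pfaffian generators. Lemma 5, with the function $\rho$ from the proof of Lemma 3, therefore gives (B). Theorem C proves part 1.

For part 2, use only the LN generators and $\exp$. Property (B) has just been proved for a larger set of generators, and all of these generators satisfy polynomial systems (1). Theorem C gives sharp cell decomposition and sharp derivatives, and [BNZ24, Theorem 1] gives (3). ∎
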